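\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\Z{\mathbb{Z}}
\newcommand\G{\mathcal{G}}
\newcommand\CC{\mathcal{C}}
\newcommand\Sf{\mathcal{S}}
\newcommand\PP{\mathcal{P}}
\newcommand\BB{\mathfrak{B}}
\newcommand\hh{\mathfrak{h}}
\newcommand\Id{\mathrm{Id}}
\newcommand\e{\varepsilon}
\newcommand\ip[2]{\langle #1\,|\,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\newtheorem*{TC}{Theorem C}
\numberwithin{equation}{section}

\title[Global control of the Benjamin--Ono equation in any time]{Global exact control of the Benjamin--Ono equation in any time in $H^s(\T)$, $s>-1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

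\begin{document}

\begin{abstract}
We show that the periodic Benjamin--Ono equation can be driven exactly from any state to any other state of the same mass, in any prescribed time, by a force supported in any open set. This holds in $H^s(\T)$ for every $s>-1/2$, which is the whole range of well-posedness. In $L^2(\T)$ we also bound the cost of the control on bounded sets of data. Laurent, Linares and Rosier had obtained exact controllability in $L^2(\T)$ for small data or in large time. The proof uses the nonlocality of the Hilbert transform to move between smooth states, and the Birkhoff coordinates to remove and to create high frequencies.
\end{abstract}

\maketitle

\section{Introduction}

We study the forced Benjamin--Ono (BO) equation on the circle $\T=\R/2\pi\Z$,
\begin{equation}\label{BO}
u_t+\mathcal H u_{xx}-uu_x=f,\qquad u(x,0)=u_0(x).
\end{equation}
The functions $u$ and $f$ are real, and $\mathcal H$ is the Fourier multiplier with symbol $-i\,\mathrm{sgn}(n)$. We write $[u]$ for the mean of $u$, and $H^s_\mu$ for the set of real $u\in H^s(\T)$ with $[u]=\mu$.

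For $f=0$, the equation describes internal waves in deep stratified fluids \cite{Be,On}. Molinet \cite{Mo} proved that it is globally well-posed in $L^2(\T)$. G\'erard, Kappeler and Topalov \cite{GKT1} showed that it is well-posed in $H^s(\T)$ for $s>-1/2$ and ill-posed for $s\le-1/2$; see also \cite{KLV}.

We want the force to act only in a nonempty open set $\omega\subset\T$ and to preserve the mass $\int_\T u\,dx$. As in the work of Russell and Zhang \cite{RZ} on the Korteweg--de Vries (KdV) equation, we take
\begin{equation}\label{defG}
f=\G h:=a(x)\Big(h(x,t)-\int_\T a(y)h(y,t)\,dy\Big),
\end{equation}
where $a\ge0$ is smooth, $\{a>0\}=\omega$ and $\int_\T a\,dx=1$. The question is the following.

\smallskip
{\bf Global Control Problem:} Given any $T>0$ and any two states $u_0,u_1$ with the same mean, is there an input $h$ for which the solution of \eqref{BO}--\eqref{defG} satisfies $u(T)=u_1$?
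\smallskip

Linares and Ortega \cite{LO} solved the linearized problem. Linares and Rosier \cite{LR} treated small data in $H^s_0$ for $1/2<s\le2$. The closest earlier result, and to our knowledge the best one, is due to Laurent, Linares and Rosier.

\begin{TA}[{\cite[Theorem 1.1]{LLR}}]
Let $u_0,u_1\in L^2(\T)$ have the same mean and norms at most $R$. There is $h\in L^2(0,T;L^2(\T))$ driving $u_0$ to $u_1$ in time $T$ if {\rm(i)} $R$ is small enough in terms of $T$, or {\rm(ii)} $T$ is large enough in terms of $R$.
\end{TA}

They also solved the forced Cauchy problem, and we shall use this.

\begin{TB}[{\cite[Theorems 1.3 and 2.1]{LLR}}]
Let $T>0$ and $\mu\in\R$. For $u_0\in H^0_\mu$ and $f\in L^2(0,T;H^0_0)$, problem \eqref{BO} has a solution $u\in C([0,T];H^0_\mu)$ which depends continuously on $(u_0,f)$. For smooth data it is the unique smooth solution.
\end{TB}

Part (ii) of Theorem A is proved by waiting until a damping has made the solution small. The global results for the KdV and cubic Schr\"odinger equations \cite{LRZ,La} need a large time for the same reason. Zhao \cite{Zh} recently obtained approximate controllability of BO in $L^2$ in any time, with a force in the span of $\sin x$ and $\cos x$. Such a force is not localized.

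Our main result removes both restrictions in Theorem A and covers every Sobolev space in which BO is well-posed.

\begin{theorem}\label{main}
Let $s>-1/2$, $\mu\in\R$ and $T>0$. For any $u_0,u_1\in H^s_\mu$ there is an input
\[
h\in C([0,T];H^s(\T))\cap C^\infty(\T\times[0,T))
\]
such that the solution $u$ of \eqref{BO}--\eqref{defG} belongs to $C([0,T];H^s_\mu)$ and satisfies $u(T)=u_1$.
\end{theorem}

In the space of Theorem A we can also bound the cost.

\begin{theorem}\label{cost}
Let $\mu\in\R$ and $T,R>0$. There is $C=C(T,R,\mu,a)$ such that any $u_0,u_1\in H^0_\mu$ with norms at most $R$ are joined in time $T$ by an input satisfying
\[
\|h\|_{L^2(0,T;L^2)}\le C\big(\|u_0-\mu\|_{L^2}+\|u_1-\mu\|_{L^2}\big).
\]
\end{theorem}

For $s<0$ the solution in Theorem \ref{main} is defined by the next result.

\begin{theorem}\label{cauchy}
Let $-1/2<s<0$ and $T>0$. The solution map $(u_0,f)\mapsto u$ of \eqref{BO} extends uniquely from smooth data to a continuous map $H^s(\T)\times L^1(0,T;H^2_0)\to C([0,T];H^s(\T))$.
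\end{theorem}

\begin{remark}
When $s\ge0$, the solution in Theorem \ref{main} is that of Theorem B. When $s<0$, Theorem \ref{cauchy} determines it on $[0,T)$, where the force is smooth, and $u(T)$ is its limit in $H^s$ as $t\to T$.
\end{remark}

\begin{remark}
The constant in Theorem \ref{cost} is not explicit, and we do not prove a bound on the cost over bounded sets for $s\ne0$. The method does not apply to local equations such as KdV.
\end{remark}

The time restriction disappears for a simple reason. Write $u=w+\phi$, where $\phi$ is supported in $\omega$ and may be very large. All the terms of \eqref{BO} that contain $\phi$ are supported in $\omega$, and can be cancelled by the force, except for $\mathcal H\phi_{xx}$. This term acts on $w$ on the whole circle, and outside $\omega$ it can approximate any function. Approximate controllability between smooth states follows. Approximation properties of this kind are known for linear nonlocal equations \cite{DSV,GSU,RS,Wa}. Shifting the unknown by an auxiliary control is a familiar step in the Agrachev--Sarychev method \cite{AS,Zh}, where the new directions come from the nonlinearity instead.

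Most of the work is in passing to exact control of rough states. For $s<0$ the flow is nowhere locally uniformly continuous \cite{GKT2}, so we cannot perturb from the linear equation as in \cite{LLR}. We write the forced equation in the Birkhoff coordinates of \cite{GK}, as was done for other perturbations of BO in \cite{Ga,GL}. We then control the high modes by an averaging argument that involves only differences of frequencies. The target is built up in infinitely many short steps, each with a smooth force.

Gassot and Laurens \cite{GL} proved the analogue of Theorem \ref{cauchy} when $f$ is a Fourier multiplier of order zero applied to $u$. Our proof is different. It adapts the derivation of G\'erard's explicit formula \cite{Ge}, and uses the equicontinuity method of \cite{KLV}.

Section 2 fixes the notation and recalls the Birkhoff coordinates. Theorem \ref{cauchy} is proved in Section 3. Section 4 deals with high frequencies, and Section 5 with smooth states and their neighborhoods. Theorems \ref{main} and \ref{cost} are proved in Sections 6 and 7. One spectral computation is left to the appendix.

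\section{Notations and Preliminary Results}

Replacing $u$ and $f$ by $\frac12u(-x,t)$ and $\frac12f(-x,t)$, we work from now on with
\begin{equation}\label{eq}
u_t=\partial_x(|D|u-u^2)+f,\qquad u(0)=u_0,\qquad D=-i\partial_x .
\end{equation}
Its flow for $f=0$ is denoted by $\Sf(t)$. We set $\widehat u(n)=[ue^{-inx}]$, $\ip uv=[u\bar v]$, $\|u\|^2=\ip uu$ and $\|u\|_s=\|(1+|D|)^su\|$. The mean $\mu$ and the exponent $s>-1/2$ are fixed, and
\[
k=\max(2,s).
\]

\subsection{Admissible forces}
Fix an open interval $I$ whose closure lies in $-\omega$. Let
\[
\CC_T=\{f\in C_c^\infty(I\times(0,T);\R):\ [f(t)]=0\text{ for all }t\},\qquad |f|_s=\sup_t\|f(t)\|_s,
\]
and let $\CC^s_T$ be the closure of $\CC_T$ in $C([0,T];H^s_0)$. In the original variables, a force $f$ of mean zero supported in a compact subset of $\omega$ equals $\G(f/a)$. It is therefore enough to control \eqref{eq} by forces of mean zero supported in $\overline I$.

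We fix $b\in C^\infty_c(I)$ with $b\ge0$ and $[b]=1$, and put $Gh=b(h-[bh])$. The operator $G$ is self-adjoint on $L^2$, and $[Gh]=0$.

Nonlocality enters through the following classical fact, which was used for unique continuation in \cite{LR}.

\begin{lemma}\label{anti}
Let $p$ be a real distribution on $\T\times(0,T)$. If $p_x$ and $\partial_x|D|p_x$ vanish on $I\times(0,T)$, then $p_x=0$ everywhere.
\end{lemma}

\begin{proof}
After testing in $t$ and mollifying in $x$, we may assume that $p$ is a smooth function of $x$, and that $r=p_{xxx}$ and $\mathcal Hr$ vanish on an interval. The function $r+i\mathcal Hr$ has no negative frequencies. It is thus the boundary value of a holomorphic function in the disc, and it vanishes on an arc. Hence $r=0$.
\end{proof}

\subsection{Birkhoff coordinates}
Let $\Pi$ be the projection onto the frequencies $n\ge0$. On $L^2_+=\Pi L^2$ consider the Toeplitz operators $T_u\varphi=\Pi(u\varphi)$ and the Lax operator $L_u=D-T_u$.

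We recall the construction of \cite{GK}. For $u\in H^0_0$, the operator $L_u$ has simple eigenvalues $\lambda_0<\lambda_1<\cdots$, and $\gamma_n=\lambda_n-\lambda_{n-1}-1\ge0$. Let $(\psi_n)$ be the orthonormal eigenbasis with $\ip1{\psi_0}>0$ and $\ip{\psi_n}{e^{ix}\psi_{n-1}}>0$. For $n\ge1$ set
\begin{equation}\label{zeta}
\zeta_n(u)=\frac{\ip1{\psi_n}}{\sqrt{\varkappa_n}},\qquad
\varkappa_n=\frac1{\lambda_n-\lambda_0}\prod_{p\ge1,\ p\ne n}\Big(1-\frac{\gamma_p}{\lambda_p-\lambda_n}\Big).
\end{equation}
Each $\varkappa_n$ is positive and continuous in $u$, and
\begin{equation}\label{trace}
|\zeta_n|^2=\gamma_n,\qquad \lambda_n=n-\sum_{p>n}\gamma_p,\qquad \|u\|^2=2\sum_{n\ge1}n\gamma_n .
\end{equation}

Let $\hh^s$ be the real Hilbert space of complex sequences with $\|z\|_s^2=\sum_{n\ge1}n^{2s}|z_n|^2<\infty$. We denote by $P_N$ the projection onto the indices $n\le N$, and set $Q_N=\Id-P_N$. For a real sequence $\theta$ we write $e^{i\theta}z=(e^{i\theta_n}z_n)_n$. We also write $|z|=(|z_n|)_n$.

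\begin{TC}[\cite{GK,GKT1}, {\cite[Theorem 1.1]{GKT2}}]
The formula $\Psi(u)=(\sqrt n\,\zeta_n(u-\mu))_{n\ge1}$ defines, by restriction or continuous extension, a real analytic diffeomorphism $\Psi:H^\sigma_\mu\to\hh^\sigma$ for every $\sigma>-1/2$. If $z=\Psi(u)$, then $\Psi(\Sf(t)u)=e^{it\Omega(z)}z$, where
\begin{equation}\label{freq}
\Omega_n(z)=n^2-2\mu n-2E_n(z),\qquad E_n(z)=\sum_{p\ge1}\min(n/p,1)\,|z_p|^2 .
\end{equation}
\end{TC}

The references treat $\mu=0$. The general case follows from the Galilean change of variables and the identity $\zeta_n(u(\cdot+y))=e^{iny}\zeta_n(u)$. Note that $\Omega_n(z)$ depends only on $|z|$ and is continuous on $\hh^{-1/2}$. We call $v$ a \emph{finite gap state} if $\Psi(v)$ has finite support. Such states are smooth.

\subsection{The forced equation in Birkhoff coordinates}
Let
\[
A(z)=d\Psi(\Psi^{-1}(z)):H^s_0\to\hh^s .
\]
If $u$ is a smooth solution of \eqref{eq}, the chain rule shows that its \emph{trajectory} $z=\Psi(u)$ satisfies
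\begin{equation}\label{ode}
\dot z_n=i\Omega_n(z)z_n+(A(z)f)_n,\qquad n\ge1 .
\end{equation}
The solutions given by Theorem B and Theorem \ref{cauchy} are limits of smooth ones, so they also satisfy \eqref{ode}. Equivalently,
\begin{equation}\label{duh}
z(t)=e^{i\theta(t)}\Big(z(0)+\int_0^te^{-i\theta}A(z)f\,dt'\Big),\qquad \theta_n(t)=\int_0^t\Omega_n(z)\,dt' .
\end{equation}

\begin{lemma}\label{semilin}
Let $\sigma\ge0$ and $(u_0,f)\in H^\sigma_\mu\times L^2(0,T;H^\sigma_0)$. The solution $u$ is continuous in $H^\sigma$ near $t=0$, and remains so as long as $\Psi(u)$ stays in a closed ball of $\hh^\sigma$ on which $A$ is bounded. The set of data for which $u\in C([0,T];H^\sigma)$ is open, and the solution map is $C^1$ on this set.
\end{lemma}

\begin{proof}
The map $z\mapsto(E_n(z))_n$ is a bounded quadratic map from $\hh^\sigma$ to $\ell^\infty$. Hence \eqref{ode} is a semilinear equation in $\hh^\sigma$, with the unitary group $e^{it(n^2-2\mu n)}$ as linear part and a smooth nonlinearity. The assertions are standard for its mild solutions. These agree with $\Psi(u)$ by uniqueness in $\hh^0$.
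\end{proof}

Together with Theorem \ref{cauchy}, this gives a stability property for every $s>-1/2$:
\begin{itemize}
\item[(S)] If $(u_0^j,f^j)\to(u_0,f)$ in $H^s_\mu\times L^2(0,T;H^k_0)$ and $u\in C([0,T];H^s)$, then $u^j\to u$ in $C([0,T];H^s)$.
\end{itemize}

\section{The Cauchy problem with a source term}

In this section $-1/2<s<0$. We denote by $S$ the multiplication by $e^{ix}$ on $L^2_+$.

\subsection{The equation after conjugation}
For smooth real $u$ define the skew-symmetric operator
\[
\PP_u=i\big(D^2-DT_u-T_uD+T_{|D|u}\big)=i\big(D^2-2T_uD+T_{|D|u-Du}\big).
\]
It satisfies
\begin{equation}\label{lax}
[\PP_u,L_u]=-T_{\partial_x(|D|u-u^2)},\qquad \PP_u1=0,\qquad [S^*,\PP_u]=i(2L_u+\Id)S^* .
\end{equation}
The first identity is the Lax equation of \cite{GK,Ge}, since $\PP_u=i(T_{|D|u}-T_u^2)+iL_u^2$. The function $|D|u-Du$ has only negative frequencies, so its Toeplitz operator annihilates $1$ and commutes with $S^*$. The other two identities then follow from $S^*D=(D+\Id)S^*$ and $S^*T_uD=T_u(D+\Id)S^*$.

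Let $u$ be a smooth solution of \eqref{eq} with $[f(t)]=0$. By energy estimates, the problem $\dot U=\PP_{u(t)}U$, $U(0)=\Id$, defines unitary operators on $L^2_+$ such that $U$ and $U^*$ preserve smooth functions. Moreover $U1=1$. Put
\[
X(t)=U^*SU,\qquad B(t)=U^*L_{u(t)}U-L_{u_0}.
\]
By \eqref{lax}, $\dot B=-U^*T_fU$ and $\dot X^*=i(2L_{u_0}+2B+\Id)X^*$. Expanding $T_f$ in powers of $S$ and $S^*$ gives the closed system
\begin{gather}
B(t)=-\int_0^t\sum_{n\ge1}\Big(\widehat f(n,t')X(t')^n+\overline{\widehat f(n,t')}\,X^*(t')^n\Big)dt',\label{sysB}\\
X=SV^*,\qquad \dot V=i(2L_{u_0}+2B+\Id)V,\qquad V(0)=\Id .\label{sysX}
\end{gather}
In particular $B(t)$ is bounded and self-adjoint, with
\[
\|B(t)\|\le\beta:=2\int_0^T\sum_{n\ge1}n|\widehat f(n,t)|\,dt\le C\|f\|_{L^1(0,T;H^2)} .
\]
Since $\Pi u=-L_u1$, we recover the solution from
\begin{equation}\label{rec}
y(t):=U^*\Pi u(t)=\Pi u_0-B(t)1,\qquad \widehat u(n,t)=\ip{y(t)}{X(t)^n1}\quad(n\ge0).
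\end{equation}

\subsection{A priori estimates}
As in \cite{KLV}, we use the norms $\|g\|_{\sigma,\kappa}=\|(|D|+\kappa)^\sigma g\|$ with $\kappa\ge1$. Fix $r\in(1/2,1+s)$ and set $\e=1+s-r$. Multiplication by $\varphi\in H^r$ is bounded on $L^2$ and on $H^{-s}$. It is therefore bounded for $\|\cdot\|_{-s,\kappa}$ uniformly in $\kappa$, and by duality
\[
\|T_g\varphi\|_{s,\kappa}\le C\|g\|_{s,\kappa}\|\varphi\|_r\le C\kappa^{-\e}\|g\|_{s,\kappa}\|\varphi\|_{1+s,\kappa}.
\]
For real $g$, interpolation with the adjoint estimate yields
\begin{equation}\label{form}
|\ip{T_g\varphi}\varphi|\le C_s\kappa^{-\e}\|g\|_{s,\kappa}\|\varphi\|^2_{1/2,\kappa}.
\end{equation}
Thus $L_g$ is defined by its quadratic form for every real $g\in H^s$.

\begin{lemma}\label{apriori}
For each $R>0$ there is $\kappa_0$ such that smooth solutions with $\|u_0\|_s\le R$ and $\beta\le R$ satisfy, for $\kappa\ge\kappa_0$, $t\in[0,T]$ and $n\ge0$,
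\[
\|u(t)\|_{s,\kappa}\le3\big(\|u_0\|_{s,\kappa}+\kappa^sR\big),\qquad \|X(t)^n1\|_{1/2}\le C(n,R).
\]
\end{lemma}

\begin{proof}
For large $\kappa$, \eqref{form} shows that $L_{u_0}+B(t)+\kappa$ lies between $\frac12(D+\kappa)$ and $2(D+\kappa)$. The same is true of $L_{u(t)}+\kappa$ as long as $C_s\kappa^{-\e}\|u(t)\|_{s,\kappa}\le\frac12$. The function $x\mapsto x^{2s}$ reverses operator inequalities, so for such times
\[
\|u(t)\|^2_{s,\kappa}\le4\|(L_{u(t)}+\kappa)^s\Pi u(t)\|^2=4\|(L_{u_0}+B(t)+\kappa)^sy(t)\|^2\le8\|y(t)\|_{s,\kappa}^2 .
\]
By \eqref{rec} this gives the first bound, whose right side is at most $6R$. If $6RC_s\kappa_0^{-\e}<\frac12$, a continuity argument extends it to $[0,T]$. The second bound follows from
\[
\ip{(L_{u_0}+B+\kappa_0)X^n1}{X^n1}=\ip{(L_{u(t)}+\kappa_0)e^{inx}}{e^{inx}}=n-[u_0]+\kappa_0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{cauchy}]
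Let $(u_0^j,f^j)$ be smooth and convergent in $H^s\times L^1(0,T;H^2_0)$. It suffices to show that the solutions $u^j$ converge in $C([0,T];H^s)$. Since $\sup_j\|u_0^j\|_{s,\kappa}\to0$ as $\kappa\to\infty$, Lemma \ref{apriori} shows that the frequencies $|n|>\kappa$ of $u^j(t)$ are small in $H^s$, uniformly in $j$ and $t$. We are left with proving that each $\widehat{u^j}(n,t)$ converges uniformly in $t$.

Say that a uniformly bounded sequence of operator families $Y_j(t)$ \emph{converges} if $Y_j\varphi$ and $Y_j^*\varphi$ converge in $C([0,T];L^2_+)$ for every $\varphi\in L^2_+$. This property is preserved by products and by integration in time. By \eqref{form} the resolvents of $L_{u_0^j}$ converge in norm, so the groups $\exp(2itL_{u_0^j})$ converge.

Let $Y(t)$ be a family of contractions, strongly continuous together with its adjoint. Insert $Y$ in place of $X$ in \eqref{sysB}, solve \eqref{sysX} for the unitary family $V$, and set $\Gamma_j(Y)=SV^*$; here the data are $(u_0^j,f^j)$. Since $\|Y^n-Z^n\|\le n\|Y-Z\|$ for contractions, Duhamel's formula gives
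\[
\|\Gamma_j(Y)(t)-\Gamma_j(Z)(t)\|\le2R\int_0^t\sup_{[0,t']}\|Y-Z\|\,dt',
\]
where $R$ bounds $\beta$ for all $j$. As $X_j=\Gamma_j(X_j)$, the iterates satisfy
\[
\sup_t\|X_j(t)-\Gamma_j^l(0)(t)\|\le(2RT)^l/l! .
\]
If $Y_j$ converges, then so does $\Gamma_j(Y_j)$, by \eqref{sysB} and the Dyson series for $V$. Hence $\Gamma_j^l(0)$ converges for each $l$. It follows that $X_j$ converges, and then that $B_j$ converges.

Consequently $y_j$ converges in $C([0,T];H^s)$. The sequence $X_j^n1$ converges in $C([0,T];L^2)$ and is bounded in $H^{1/2}$, so it converges in $C([0,T];H^{-s})$. We conclude by \eqref{rec}.
\end{proof}

\section{High-frequency control}\label{secHF}

We return to arbitrary $s>-1/2$. Let $(\mathcal T\eta)_n=\sum_{p\ge1}\widehat b(n-p)\eta_p$. The following lemma is proved in the appendix.

\begin{lemma}\label{toeplitz}
If $z$ has finite support, then $A(z)GA(z)^{-1}-\mathcal T$ is compact on $\hh^s$.
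\end{lemma}

Fix $z_*\in\hh^s$. The constants of this section may depend on $z_*$. Choose $\delta\in(0,1]$ so that, on the closed ball $\BB$ of center $z_*$ and radius $3\delta$, the map $A$ is Lipschitz and
\[
\|(A(z)-A(z'))GA(z')^{-1}\|\le1/4\qquad(z,z'\in\BB).
\]
Choose $z'\in\BB$ with finite support and set $W=GA(z')^{-1}$. By Theorem C, $W$ maps finitely supported sequences to smooth functions. By Lemma \ref{toeplitz}, there is a compact operator $K$ with
\begin{equation}\label{AW}
\|A(z)W-\mathcal T-K\|\le1/4\qquad(z\in\BB).
\end{equation}

On $\BB$ we have $|\Omega_n|\le C_0n^2$. Define
\[
m(\tau)=\sup\big\{\|e^{i\theta}z_*-z_*\|_s:\ |\theta_n|\le C_0n^2\tau\text{ for all }n\big\}.
\]
By dominated convergence, $m(\tau)\to0$ as $\tau\to0$. Finally, fix $\chi\in C_c^\infty(0,1)$ with $\chi\ge0$ and $\int\chi=1$, and put
\[
\chi_\tau(t)=\tau^{-1}\chi(t/\tau),\qquad C_*=1+2\|\chi\|_{L^\infty}\|W\|\max\big(1,\sup_\BB\|A\|\big).
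\]

\subsection{Averaging}
For a measurable path $z:[0,\tau]\to\BB$, define $\theta$ as in \eqref{duh} and let
\[
\Lambda_z(t)\eta=\int_0^t\chi_\tau\,e^{-i\theta}A(z)We^{i\theta}\eta\,dt',\qquad \eta\in\hh^s .
\]
Note that $\|\Lambda_z(t)\|\le(C_*-1)/2$.

\begin{lemma}\label{average}
For each $\tau\in(0,1]$ there is $N(\tau)$ such that, for every such path and every $N\ge N(\tau)$,
\[
\|Q_N(\Lambda_z(\tau)-\Id)Q_N\|\le1/2 .
\]
\end{lemma}

\begin{proof}
We use \eqref{AW}. The operators $e^{i\theta}$ are isometries commuting with $Q_N$, so $K$ contributes at most $\|Q_NK\|$, which tends to $0$. The diagonal of $\mathcal T$ contributes $\widehat b(0)\Id=\Id$.

Let $l\ne0$ and $n,n+l>N$. Since $|E_{n+l}(z)-E_n(z)|\le|l|\,\|z\|^2_{-1/2}$, we have
\[
\theta_{n+l}(t)-\theta_n(t)=l(2n+l)t+r(t),\qquad|\dot r|\le C|l| .
\]
One integration by parts gives $\big|\int\chi_\tau e^{i(\theta_{n+l}-\theta_n)}dt\big|\le C/(\tau N)$. The off-diagonal part of $\mathcal T$ therefore contributes at most $C(\tau N)^{-1}\sum_l|\widehat b(l)|(1+|l|)^{|s|}$, which also tends to $0$.
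\end{proof}

\subsection{Removing and creating high modes}

\begin{prop}\label{HF}
There is $\tau_0\in(0,1]$ with the following property. Let $0<\tau\le\tau_0$ and $N\ge N(\tau)$. Let $w\in\hh^s$ satisfy
\[
\|w-z_*\|_s\le\delta,\qquad\rho:=\|Q_Nw\|_s\le\tau .
\]
For each of the two conditions below, there is a sequence of forces $f^M\in\CC_\tau$ with trajectories $z^M\in C([0,\tau];\BB)$ that satisfies it:
\begin{itemize}
\item[(i)] $z^M(0)=w$, and $z^M(\tau)$ converges in $\hh^s$ to a point of $P_N\hh^s$;
\item[(ii)] $z^M(0)$ is a convergent sequence in $P_N\hh^s$, and $z^M(\tau)\to w$ in $\hh^s$.
\end{itemize}
In both cases, for all $t,t'\in[0,\tau]$,
\begin{equation}\label{HFest}
|f^M|_s\le C_*\rho/\tau,\qquad\big\|z^M(t)-e^{i(\theta^M(t)-\theta^M(t'))}z^M(t')\big\|_s\le C_*\rho ,
\end{equation}
where $\theta^M$ is associated with $z^M$ by \eqref{duh}.
\end{prop}

\begin{proof}
Take $\tau_0$ with $m(\tau_0)+C_*\tau_0\le\delta/2$. It will be decreased once more in Step 2.

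\emph{Step 1: the modes up to $M$.} Let $M>N$ and $F=P_MQ_N\hh^s$. Let $\mathcal K$ be the set of pairs $(\xi,y)$ such that $y\in C([0,\tau];F)$, $\sup_t\|y(t)\|_s\le2\rho$, and
\[
\xi=w\ \text{ in case (i)},\qquad\xi\in P_N\hh^s,\ \|\xi-z_*\|_s\le2\delta\ \text{ in case (ii)}.
\]
This set is closed, convex and nonempty; in case (ii) it contains $(P_Nw,0)$.

Given $(\xi,y)\in\mathcal K$, let $z$ be the trajectory with $z(0)=\xi$ and force $\chi_\tau Wy$. As long as $z$ stays in $\BB$, formula \eqref{duh} gives
\[
\|z(t)-z_*\|_s\le2\delta+m(\tau)+C_*\rho\le5\delta/2 .
\]
Hence $z\in C([0,\tau];\BB)$, by Theorem \ref{cauchy} if $s<0$ and by Lemma \ref{semilin} if $s\ge0$.

Put $q=-w$ in case (i) and $q=e^{-i\theta(\tau)}w$ in case (ii). By Lemma \ref{average} there is a unique $\eta\in F$ with
\begin{equation}\label{eta}
P_MQ_N\Lambda_z(\tau)\eta=P_MQ_Nq,
\end{equation}
and $\|\eta\|_s\le2\rho$. Define $\tilde y(t)=e^{i\theta(t)}\eta$, and
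\[
\tilde\xi=w\ \text{ in case (i)},\qquad\tilde\xi=P_N(q-\Lambda_z(\tau)\eta)\ \text{ in case (ii)}.
\]
In case (ii), $\|\tilde\xi-z_*\|_s\le\delta+m(\tau)+C_*\rho\le2\delta$. So $(\xi,y)\mapsto(\tilde\xi,\tilde y)$ maps $\mathcal K$ to itself. It is continuous by (S). Its range is relatively compact, since $P_M\hh^s$ has finite dimension and $\tilde y$ has Lipschitz constant at most $2\rho C_0M^2$.

Schauder's theorem gives a fixed point. We mark the corresponding objects with the index $M$, and write $\Lambda^M=\Lambda_{z^M}$. By \eqref{duh},
\begin{equation}\label{fixed}
z^M(t)=e^{i\theta^M(t)}\big(\xi^M+\Lambda^M(t)\eta^M\big).
\end{equation}
Consequently
\begin{equation}\label{end}
P_MQ_Nz^M(\tau)=0\ \text{ in case (i)},\qquad P_Mz^M(\tau)=P_Mw\ \text{ in case (ii)}.
\end{equation}

\emph{Step 2: strong convergence.} By \eqref{ode}, each coordinate $z_n^M$ is Lipschitz in $t$, uniformly in $M$. Passing to a subsequence, we may assume that $\xi^M\to\xi$, that $\eta^M\rightharpoonup\eta$, and that $z^M(t)\rightharpoonup z(t)$ for every $t$. The path $z$ is weakly continuous with values in $\BB$. Let $\theta$, $q$ and $\Lambda=\Lambda_z$ be associated with it.

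The embedding $\hh^s\subset\hh^{-1/2}$ is compact, so $\theta^M_n(t)\to\theta_n(t)$ for all $n$ and $t$. Hence $e^{\pm i\theta^M(t)}\to e^{\pm i\theta(t)}$ strongly, and $q^M\to q$. Set
\[
d_1=\sup_t\limsup_M\|z^M(t)-z(t)\|_s,\qquad d_2=\limsup_M\|\eta^M-\eta\|_s .
\]
Since $A$ is Lipschitz on $\BB$, dominated convergence and Fatou's lemma give
\[
\limsup_M\|(\Lambda^M(t)-\Lambda(t))\eta\|_s\le C_1\rho\,d_1,\qquad C_1=2\|W\|\,\mathrm{Lip}(A).
\]
Recall that if $x^M\rightharpoonup x$ in a Hilbert space, then $\limsup\|x^M-x\|\le\limsup\|x^M-x'\|$ for every $x'$. We first compare \eqref{fixed} with $e^{i\theta(t)}(\xi+\Lambda(t)\eta)$, and get
\[
d_1\le C_*d_2+C_1\rho\,d_1 .
\]
Next, \eqref{eta} reads $\eta^M=P_MQ_N\big(q^M-(\Lambda^M(\tau)-\Id)\eta^M\big)$. We compare it with $Q_N\big(q-(\Lambda(\tau)-\Id)\eta\big)$ and use Lemma \ref{average}, which gives
\[
d_2\le d_2/2+C_1\rho\,d_1 .
\]
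If $(2C_*+1)C_1\tau_0<1$, these inequalities force $d_1=0$. Thus $z^M(\tau)\to z(\tau)$ in $\hh^s$, and \eqref{end} gives (i) or (ii).

\emph{Step 3: smoothing in time.} The forces obtained so far are smooth in $x$ and continuous in $t$. Mollifying them in $t$ puts them in $\CC_\tau$ and preserves the bound $|f^M|_s\le2\|\chi\|_{L^\infty}\|W\|\rho/\tau$. By (S), we can do so while moving $z^M$ by less than $\min(\delta/2,1/M)$. Then \eqref{HFest} follows from this bound and \eqref{duh}.
\end{proof}

\section{Control near smooth states}

\subsection{Large data}
The next proposition is where the restriction on the time is removed.

\begin{prop}\label{runge}
Let $\tau>0$, and let $v,v'$ be smooth with mean $\mu$. There are forces $f^j\in\CC_\tau$ whose solutions $u^j$, with $u^j(0)=v$, satisfy $u^j(\tau)\to v'$ in $H^k$.
\end{prop}

\begin{proof}
The space $\{\partial_x|D|\phi+\psi:\ \phi,\psi\in\CC_\tau\}$ is dense in $L^2(0,\tau;H^k_0)$. Indeed, suppose that $p\in L^2(0,\tau;H^{-k}_0)$ annihilates it. The class $\CC_\tau$ contains the $x$-derivative of every real test function on $I\times(0,\tau)$. Hence $p_x=\partial_x|D|p_x=0$ there, and $p=0$ by Lemma \ref{anti}.

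The path $w(t)=(1-t/\tau)v+(t/\tau)v'$ solves \eqref{eq} with the force $g=w_t-\partial_x(|D|w-w^2)$, which is smooth and has mean zero. Choose $\phi^j,\psi^j\in\CC_\tau$ such that
\[
g^j=\partial_x|D|\phi^j+\psi^j\longrightarrow g\quad\text{in }L^2(0,\tau;H^k_0).
\]
Let $w^j$ be the smooth solution with data $(v,g^j)$. By Lemma \ref{semilin}, $w^j(\tau)\to v'$ in $H^k$. The function $u^j=w^j+\phi^j$ agrees with $w^j$ at $t=0$ and $t=\tau$, and it solves \eqref{eq} with the force
\[
f^j=\psi^j+\partial_t\phi^j+\partial_x\big(2w^j\phi^j+(\phi^j)^2\big)\in\CC_\tau .\qedhere
\]
\end{proof}

\subsection{Local control along a finite gap solution}
The forces in Proposition \ref{runge} may be very large. We also need to correct small errors at small cost.

\begin{prop}\label{local}
Let $\sigma\ge0$, $\tau>0$, and let $v$ be a finite gap state. There is $C>0$ such that, if $u_0,u_1\in H^\sigma_\mu$ and
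\[
\Delta=\|u_0-v\|_\sigma+\|u_1-\Sf(\tau)v\|_\sigma
\]
is small enough, then some $f\in\CC^\sigma_\tau$ drives $u_0$ to $u_1$, with $|f|_\sigma+\sup_t\|u(t)-\Sf(t)v\|_\sigma\le C\Delta$.
\end{prop}

\begin{proof}
Let $\bar u(t)=\Sf(t)v$. By Lemma \ref{semilin}, the map $(u_0,f)\mapsto(u_0,u(\tau))$ is $C^1$ near $(v,0)$ in $H^\sigma_\mu\times\CC^\sigma_\tau$. By the Lyusternik--Graves theorem, a $C^1$ map between Banach spaces is open at a linear rate wherever its differential is onto. So it suffices to show that the bounded operator
\[
\mathcal L:\CC^\sigma_\tau\to H^\sigma_0,\qquad\mathcal Lf=w(\tau),\qquad w_t=\partial_x(|D|w-2\bar uw)+f,\quad w(0)=0,
\]
is onto.

\emph{The range is dense.} Suppose that $p_\tau\in H^{-\sigma}_0$ annihilates it. Since $\bar u$ is smooth, energy estimates give a solution $p\in C([0,\tau];H^{-\sigma})$ of
\[
p_t=\partial_x|D|p-2\bar up_x,\qquad p(\tau)=p_\tau .
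\]
For $f\in\CC_\tau$ we have $\int_0^\tau\ip fp\,dt=\ip{w(\tau)}{p_\tau}=0$. Thus $p_x=0$ on $I\times(0,\tau)$. Differentiating the equation in $x$, we find that $\partial_x|D|p_x=0$ there too. Lemma \ref{anti} gives $p_\tau=0$.

\emph{The range is closed.} We use Section \ref{secHF} with $s=\sigma$ and $z_*=\Psi(v)$. Let $\theta(t)=t\Omega(z_*)$ and $z(t)=e^{i\theta(t)}z_*$. Choose $\tau'\le\min(\tau,1)$ so that $z(t)\in\BB$ on $[0,\tau']$, and then $N\ge N(\tau')$ with $Q_Nz_*=0$. Since $z_n=0$ for $n>N$, the linearization of \eqref{ode} shows that $y=A(z)w$ satisfies
\[
\dot y_n=i\Omega_n(z_*)y_n+(A(z)f)_n,\qquad n>N .
\]
For $\eta\in Q_N\hh^\sigma$ take $f=\chi_{\tau'}We^{i\theta}\eta$, which lies in $\CC^\sigma_\tau$ by mollification. Then $Q_Ny(\tau)=e^{i\theta(\tau)}Q_N\Lambda_z(\tau')\eta$. By Lemma \ref{average}, this takes every value in $Q_N\hh^\sigma$. Hence the range of $\mathcal L$ has finite codimension. Being the range of a bounded operator between Banach spaces, it is then closed.
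\end{proof}

\begin{prop}\label{correct}
Let $v$ be a finite gap state and $\tau,\e>0$. There is $\alpha>0$ with the following property. If $u_0\in H^s_\mu$ and $v'\in H^k_\mu$ satisfy
\[
\|u_0-v\|_s<\alpha,\qquad\|v'-\Sf(\tau)v\|_k<\alpha,
\]
then there are forces $f^M\in\CC_\tau$ whose solutions $u^M\in C([0,\tau];H^s)$, with $u^M(0)=u_0$, satisfy
\[
|f^M|_s\le\e,\qquad\sup_t\|u^M(t)-\Sf(t)v\|_s\le\e,\qquad u^M(\tau)\to v'\text{ in }H^s .
\]
\end{prop}

\begin{proof}
We use Section \ref{secHF} with $z_*=\Psi(v)$. Fix $\tau'=\min(\tau_0,\tau/2)$ and $N\ge N(\tau')$ with $Q_Nz_*=0$. Below, $o(1)$ tends to zero with $\alpha$, uniformly in $M$, $t$ and the data.

On $[0,\tau']$ apply Proposition \ref{HF}(i) to $w=\Psi(u_0)$, for which $\rho\le\|w-z_*\|_s=o(1)$. By \eqref{HFest}, the forces are $o(1)$ and $z^M(t)=e^{i\theta^M(t)}z_*+o(1)$ in $\hh^s$. Since $\Omega_n(z)$ depends only on $|z|$, we get $\theta_n^M(t)=t\Omega_n(z_*)+o(1)$ for $n\le N$. Therefore
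\[
z^M(t)=\Psi(\Sf(t)v)+o(1)\quad\text{in }\hh^s .
\]
Let $\tilde v$ be the limit of $u^M(\tau')$. Both $\Psi(\tilde v)$ and $\Psi(\Sf(\tau')v)$ lie in the fixed finite-dimensional space $P_N\hh^s$. By Theorem C, $\tilde v=\Sf(\tau')v+o(1)$ in $H^k$.

On $[\tau',\tau]$, Proposition \ref{local} with $\sigma=k$ drives $\tilde v$ to $v'$. The force and the distance to $\Sf(t)v$ are $o(1)$ in $H^k$. Approximate this force in the norm $|\cdot|_k$ by smooth admissible forces, and apply these to the states $u^M(\tau')$. By (S), the conclusion holds for large $M$.
\end{proof}

\section{Control Results}

\begin{proof}[Proof of Theorem \ref{main}]
We first construct a chain of finite gap states leading to $u_1$. We then show that a solution can follow the chain, and that it can reach the chain from $u_0$.

\emph{Step 1: the chain.} We use Section \ref{secHF} with $z_*=\Psi(u_1)$. For $j\ge1$ choose successively $\tau_j>0$, $\e_j>0$ and $N_j\ge N(\tau_j)$ such that
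\[
\tau_j\le\min(\tau_0,2^{-j}),\quad m(\tau_j)\le2^{-j},\quad\e_j\le2^{-j}\tau_j,\quad2C_*\sum_{i>j}\e_i\le\e_j,\quad\|Q_{N_j}z_*\|_s\le\e_j .
\]
Put
\[
r_j=\sum_{i\ge j}(2^{1-i}+2C_*\e_i),\qquad t_j=T-2\sum_{i\ge j}\tau_i,
\]
and fix $j_0$ with $r_{j_0}\le\delta$ and $t_{j_0}>T/2$.

Let $J>j_0$. Starting from $z^{J,J}=z_*$, we define points $z^{J,j}$, $j_0\le j\le J$, by downward induction, so that
\begin{equation}\label{ind}
\|z^{J,j}-z_*\|_s\le r_j,\qquad\big\||z^{J,j}|-|z_*|\big\|_s\le2C_*\sum_{i\ge j}\e_i .
\end{equation}
Suppose that \eqref{ind} holds at rank $j+1$, and let $w=z^{J,j+1}$. Then $\|w-z_*\|_s\le\delta$ and $\|Q_{N_j}w\|_s\le2\e_j\le\tau_j$. Apply Proposition \ref{HF}(ii) with $\tau=\tau_j$ and $N=N_j$, and let $\xi^{J,j}\in P_{N_j}\hh^s$ be the limit of the initial values. By \eqref{HFest},
\begin{equation}\label{stage}
|f^M|_s\le2^{1-j}C_*,\qquad\limsup_M\sup_t\|z^M(t)-z_*\|_s\le r_{j+1}+m(\tau_j)+2C_*\e_j\le r_j-2^{-j},
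\end{equation}
and $\big\||\xi^{J,j}|-|w|\big\|_s\le2C_*\e_j$. Flowing backward freely, set
\[
z^{J,j}=e^{-i\tau_j\Omega(\xi^{J,j})}\xi^{J,j}\in P_{N_j}\hh^s .
\]
This preserves the moduli and increases the distance to $z_*$ by at most $m(\tau_j)$. So \eqref{ind} holds at rank $j$.

For fixed $j$, the points $z^{J,j}$ with $J>j$ are bounded in a finite-dimensional space. Along a diagonal subsequence in $J$ they converge, for every $j\ge j_0$, to $\Psi(v_j)$, where $v_j$ is a finite gap state with $\|\Psi(v_j)-z_*\|_s\le r_j$. Moreover $\xi^{J,j}\to\Psi(\Sf(\tau_j)v_j)$ in $P_{N_j}\hh^s$, hence in $\hh^k$.

Let $\alpha_j$ be given by Proposition \ref{correct} for $v=v_j$, $\tau=\tau_j$ and $\e=2^{-j}$. For each $j\ge j_0$, take first $J$ and then $M$ large in the construction above. This gives a smooth solution $w_j$ on $[0,\tau_j]$, with a force $g_j\in\CC_{\tau_j}$, such that
\begin{equation}\label{link}
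\|w_j(0)-\Sf(\tau_j)v_j\|_k<\alpha_j,\qquad\|w_j(\tau_j)-v_{j+1}\|_s<\alpha_{j+1},
\end{equation}
and, by \eqref{stage},
\begin{equation}\label{link2}
|g_j|_s\le2^{1-j}C_*,\qquad\sup_t\|\Psi(w_j(t))-z_*\|_s\le r_j .
\end{equation}

\emph{Step 2: following the chain.} Suppose that a solution satisfies
\begin{equation}\label{near}
\|u(t_j)-v_j\|_s<\alpha_j .
\end{equation}
On $[t_j,t_j+\tau_j]$ use Proposition \ref{correct} with $v'=w_j(0)$. It brings $u$ as close to $w_j(0)$ in $H^s$ as we wish. On $[t_j+\tau_j,t_{j+1}]$ use the force $g_j$, translated in time. By (S) and \eqref{link}, we can arrange that $u$ stays within $2^{-j}$ of the translate of $w_j$ and that \eqref{near} holds at rank $j+1$.

So if \eqref{near} holds for $j=j_0$, we obtain a force $f$ and a solution $u$ on $[t_{j_0},T)$. The force is smooth, because each piece vanishes near the ends of its time interval. On $[t_j,t_{j+1}]$ we have $\|f(t)\|_s\le2^{1-j}C_*$, so $f(t)\to0$ in $H^s$ as $t\to T$. On the same interval, $u(t)$ is within $2^{-j}$ either of $\Sf(t-t_j)v_j$ or of a value of $w_j$. By \eqref{link2} and the choice of $\tau_j$, the images of these states under $\Psi$ are within $r_j+2^{-j}$ of $z_*$. Hence $u(t)\to u_1$ in $H^s$ as $t\to T$.

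\emph{Step 3: reaching the chain.} Apply Proposition \ref{HF}(i), now with $z_*=w=\Psi(u_0)$. Take $\tau\le T/4$ small, and then $N\ge N(\tau)$ so large that $\|Q_Nw\|_s\le\tau$. We obtain forces $f^M\in\CC_\tau$ whose solutions start from $u_0$ and converge at time $\tau$, in $H^s$, to a finite gap state $v$.

By Proposition \ref{runge}, a smooth admissible force on $[\tau,t_{j_0}]$ drives $v$ to a state at $H^s$-distance less than $\alpha_{j_0}$ from $v_{j_0}$. By (S), it does the same for $u^M(\tau)$ when $M$ is large. This gives \eqref{near} for $j=j_0$.

The complete force is smooth on $\T\times[0,T)$ and belongs to $\CC^s_T$. Returning to the original variables and taking $h=f/a$ ends the proof.
\end{proof}

\section{Bounded sequences and the cost in $L^2$}

In this section we prove Theorem \ref{cost}. Equation \eqref{eq} is invariant under $(x,t,f)\mapsto(-x,-t,-f)$, and both $I$ and $T$ are arbitrary. So it suffices to treat $u_1=\mu$.

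Let $c_T(u_0)$ be the infimum of the $L^2(0,T;H^0_0)$ norms of the forces supported in $\overline I$ that drive $u_0$ to $\mu$ in time $T$. Proposition \ref{local} with $\sigma=0$ and $v=\mu$ gives $c_T(u_0)\le C\|u_0-\mu\|$ near $\mu$. It remains to show that $c_T$ is bounded on balls of $H^0_\mu$.

We know that $c_T$ is locally bounded for every $T$. Indeed, Theorem \ref{main} drives a given state to $\mu$ in time $T/2$. The same force drives nearby states close to $\mu$, where the previous estimate applies.

Suppose, for a contradiction, that $\|u_0^j\|\le R$ and $c_T(u_0^j)\to\infty$. We may assume that $u_0^j\rightharpoonup u_0$ in $L^2$. Let $\bar u(t)=\Sf(t)u_0$ and $\tau=T/2$. For a constant $\nu>0$, let $u^j$ solve \eqref{eq} with $u^j(0)=u_0^j$ and the feedback
\begin{equation}\label{feedback}
f^j=-\nu G^2(u^j-\bar u).
\end{equation}
In Birkhoff coordinates this is a semilinear equation in $\hh^0$ with a locally Lipschitz nonlinearity, so it has a unique maximal solution. The energy identity gives
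\begin{equation}\label{energy}
\frac d{dt}\|u^j\|^2=-2\nu\ip{G(u^j-\bar u)}{Gu^j}\le\frac\nu2\|G\bar u\|^2 .
\end{equation}
Thus $u^j$ and $f^j$ are bounded in $L^2(\T)$, uniformly in $j$ and $t\le\tau$. By Theorem B, $u^j$ then has a limit in $L^2$ at any finite endpoint of its interval of existence. Hence it exists on $[0,\tau]$.

\begin{lemma}\label{weak}
Along a subsequence, $u^j\to\bar u$ in $C([0,\tau];H^{-1/4})$.
\end{lemma}

\begin{proof}
The derivatives $u^j_t$ are bounded in $H^{-2}$. So a subsequence converges in $C([0,\tau];H^{-1/4})$ to some $u$, which is bounded and weakly continuous in $L^2$. By Theorem C with $\sigma=-1/4$, the path $\Psi(u)$ satisfies \eqref{ode} with $f=-\nu G^2(u-\bar u)$. The path $\Psi(\bar u)$ solves the same closed-loop equation, with the same initial value. By uniqueness in $C([0,\tau];\hh^0)$, it is enough to prove that $t\mapsto\|u(t)\|$ is continuous.

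Let $\mathcal E_n=E_n\circ\Psi$. By \eqref{trace}, for $v\in H^0_\mu$,
\[
\mathcal E_n(v)=\sum_{p=0}^{n-1}\big(p-\lambda_p(v-\mu)\big),\qquad0\le\mathcal E_n(v)\nearrow\tfrac12\|v-\mu\|^2 .
\]
By Ky Fan's principle, the sum of the $n$ lowest eigenvalues is a minimum of affine functions of $v$. So the $\mathcal E_n$ are convex. Being uniformly bounded on every ball, they are uniformly Lipschitz on every ball. Along smooth solutions, $\frac d{dt}\mathcal E_n(u)=d\mathcal E_n(u)f$. By approximation, it follows that
\[
|\mathcal E_n(u^j(t))-\mathcal E_n(u^j(t'))|\le C|t-t'|,
\]
with $C$ independent of $n$ and $j$. Each $\mathcal E_n$ is continuous on $H^{-1/4}_\mu$. Letting $j\to\infty$ and then $n\to\infty$, we see that $\|u(t)-\mu\|^2$ is Lipschitz.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{cost}]
Let $r^j=u^j-\bar u$. By Lemma \ref{weak}, $\ip{r^j(t)}\varphi\to0$ uniformly for $t\in[0,\tau]$ and for $\varphi$ in any compact subset of $L^2$. Subtracting the equations for $u^j$ and $\bar u$ gives
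\[
\partial_x\big((r^j)^2\big)=-r^j_t+\partial_x|D|r^j-2\partial_x(\bar ur^j)-\nu G^2r^j .
\]
The right side is linear in $r^j$. Testing against a periodic primitive of $b^2-[b^2]$ and integrating in time, we get, uniformly in $t$,
\[
\int_0^t\|br^j\|^2dt'=[b^2]\int_0^t\|r^j\|^2dt'+o(1).
\]
We also have $Gr^j=br^j+o(1)$ in $L^2$, $\ip{Gr^j}{G\bar u}=o(1)$, and $\|u^j(t)\|^2=\|u_0\|^2+\|r^j(t)\|^2+o(1)$. The identity in \eqref{energy} therefore becomes
\[
\|r^j(t)\|^2=\|r^j(0)\|^2-2\nu[b^2]\int_0^t\|r^j\|^2dt'+o(1).
\]
Since $[b^2]\ge1$, this yields $\limsup_j\|r^j(\tau)\|\le2Re^{-\nu\tau}$.

The state $\bar u(\tau)$ does not depend on $\nu$. Choose $\nu$ so large that $u^j(\tau)$ eventually lies in a neighborhood of $\bar u(\tau)$ on which $c_\tau$ is bounded. Then
\[
c_T(u_0^j)\le\|f^j\|_{L^2(0,\tau;L^2)}+c_\tau(u^j(\tau))
\]
is bounded along the subsequence, which is a contradiction.
\end{proof}

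\appendix

\section{Proof of Lemma \ref{toeplitz}}

At high frequency the Birkhoff map is close to Tao's gauge transform; see \cite{GKT3}. We need only the following simple form of this fact.

Let $\Psi^{-1}(z)=\mu+v$, where $z_n=0$ for $n>N$, and let $\lambda_n,\psi_n,\varkappa_n$ refer to $v$. The eigenfunctions are smooth. By \cite{GK} (see also \cite[Section 1]{GKT2}),
\[
\lambda_n=n,\qquad\psi_n=e^{inx}g\quad(n>N),\qquad g=e^{i\partial_x^{-1}v}.
\]
By \eqref{zeta}, $n\varkappa_n\to1$ and $1=\sum_{p\le N}\ip1{\psi_p}\psi_p$.

Let $h$ be smooth, real and of mean zero. Denote by $\psi_n'$ the derivative of $\psi_n(v+\e h)$ at $\e=0$. First-order perturbation theory gives
\[
\ip{\psi_p}{\psi_n'}=\frac{\ip{h\psi_p}{\psi_n}}{\lambda_p-\lambda_n}\qquad(p\ne n).
\]
For $n>N$ we have $\ip1{\psi_n}=0$, and hence
\[
(A(z)h)_n=\sqrt{\frac n{\varkappa_n}}\,\ip1{\psi_n'}=\sum_{p\le N}\frac{\sqrt{n/\varkappa_n}}{\lambda_p-n}\,\ip1{\psi_p}\,\widehat{\bar g\psi_ph}(n).
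\]
Each fraction in the last sum tends to $-1$ as $n\to\infty$. Therefore $A(z)-A_0$ is compact from $H^s_0$ to $\hh^s$, where
\[
A_0h=-\big(\widehat{\bar gh}(n)\big)_{n\ge1}.
\]
The operator $G$ differs from multiplication by $b$ by an operator of rank one. Moreover,
\[
\big(A_0(bh)-\mathcal TA_0h\big)_n=-\sum_{p\le0}\widehat b(n-p)\,\widehat{\bar gh}(p),\qquad n\ge1,
\]
and this operator is smoothing because $\widehat b$ decays rapidly. Thus $A(z)G-\mathcal TA(z)$ is compact. Composing with $A(z)^{-1}$ proves the lemma.\qed

\begin{thebibliography}{99}

\bibitem{AS} A. Agrachev and A. Sarychev, \emph{Navier--Stokes equations: controllability by means of low modes forcing}, J. Math. Fluid Mech. 7 (2005).

\bibitem{Be} T. B. Benjamin, \emph{Internal waves of permanent form in fluids of great depth}, J. Fluid Mech. 29 (1967).

\bibitem{DSV} S. Dipierro, O. Savin and E. Valdinoci, \emph{All functions are locally $s$-harmonic up to a small error}, J. Eur. Math. Soc. 19 (2017).

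\bibitem{Ga} L. Gassot, \emph{Long time behavior of solutions for a damped Benjamin--Ono equation}, Math. Z. 300 (2022).

\bibitem{GL} L. Gassot and T. Laurens, \emph{Global well-posedness for the ILW equation in $H^s(\T)$ for $s>-\frac12$}, arXiv:2506.05149.

\bibitem{Ge} P. G\'erard, \emph{An explicit formula for the Benjamin--Ono equation}, Tunis. J. Math. 5 (2023).

\bibitem{GK} P. G\'erard and T. Kappeler, \emph{On the integrability of the Benjamin--Ono equation on the torus}, Comm. Pure Appl. Math. 74 (2021).

\bibitem{GKT1} P. G\'erard, T. Kappeler and P. Topalov, \emph{Sharp well-posedness results of the Benjamin--Ono equation in $H^s(\T,\R)$ and qualitative properties of its solutions}, Acta Math. 231 (2023).

\bibitem{GKT2} P. G\'erard, T. Kappeler and P. Topalov, \emph{On the analyticity of the nonlinear Fourier transform of the Benjamin--Ono equation on $\T$}, arXiv:2109.08988.

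\bibitem{GKT3} P. G\'erard, T. Kappeler and P. Topalov, \emph{On smoothing properties and Tao's gauge transform of the Benjamin--Ono equation on the torus}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

\bibitem{GSU} T. Ghosh, M. Salo and G. Uhlmann, \emph{The Calder\'on problem for the fractional Schr\"odinger equation}, Anal. PDE 13 (2020).

\bibitem{KLV} R. Killip, T. Laurens and M. Vi\c{s}an, \emph{Sharp well-posedness for the Benjamin--Ono equation}, Invent. Math. 236 (2024).

\bibitem{La} C. Laurent, \emph{Global controllability and stabilization for the nonlinear Schr\"odinger equation on an interval}, ESAIM Control Optim. Calc. Var. 16 (2010).

\bibitem{LLR} C. Laurent, F. Linares and L. Rosier, \emph{Control and stabilization of the Benjamin--Ono equation in $L^2(\T)$}, Arch. Ration. Mech. Anal. 218 (2015); arXiv:1402.2621.

\bibitem{LRZ} C. Laurent, L. Rosier and B.-Y. Zhang, \emph{Control and stabilization of the Korteweg--de Vries equation on a periodic domain}, Comm. Partial Differential Equations 35 (2010).

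\bibitem{LO} F. Linares and J. H. Ortega, \emph{On the controllability and stabilization of the linearized Benjamin--Ono equation}, ESAIM Control Optim. Calc. Var. 11 (2005).

\bibitem{LR} F. Linares and L. Rosier, \emph{Control and stabilization of the Benjamin--Ono equation on a periodic domain}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem{Mo} L. Molinet, \emph{Global well-posedness in $L^2$ for the periodic Benjamin--Ono equation}, Amer. J. Math. 130 (2008).

\bibitem{On} H. Ono, \emph{Algebraic solitary waves in stratified fluids}, J. Phys. Soc. Japan 39 (1975).

\bibitem{RS} A. R\"uland and M. Salo, \emph{Quantitative approximation properties for the fractional heat equation}, arXiv:1708.06300.

\bibitem{RZ} D. L. Russell and B.-Y. Zhang, \emph{Exact controllability and stabilizability of the Korteweg--de Vries equation}, Trans. Amer. Math. Soc. 348 (1996).

\bibitem{Wa} M. Warma, \emph{Approximate controllability from the exterior of space-time fractional diffusive equations}, arXiv:1802.08028.

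\bibitem{Zh} J.-C. Zhao, \emph{The Benjamin--Ono equation with 2D control input: approximate controllability and its application}, arXiv:2604.24130.

\end{thebibliography}

\end{document}
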